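\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\fk}{\mathfrak}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\wt}{\widetilde}
\newcommand{\der}{\mathrm{der}}
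\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Cart}{Cart}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}

\title{\Large Hecke algebras of arbitrary level in equal and mixed characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Let $\bG$ be a split reductive group, and $F$ a local field whose residue characteristic $p$ is odd and prime to the order of the Weyl group.
We prove that the Hecke algebra of $\bG(F)$ over $\overline{\ZZ}[1/p]$, with its filtration by congruence levels, depends only on the residue field of $F$.
In particular, $\bG(\QQ_p)$ and $\bG(\mathbb{F}_p((t)))$ have isomorphic Hecke algebras at every level.
This removes the closeness assumption from the theorem of Kazhdan.
\end{abstract}

\section{Introduction}
How much of the representation theory of a reductive group over a local field depends on the characteristic of the field?
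At Iwahori level nothing does.
This is classical for Hecke algebras, and Bando \cite{Ban} proved it for the spherical and affine Hecke categories; see also \cite{YZ,BC}.
In this paper, we answer the question for Hecke algebras of arbitrary level.

Let $\bG$ be a split connected reductive group, and $F$ a non-archimedean local field with ring of integers $\mathcal{O}$ and maximal ideal $\fk{p}$.
Put $K_m=\ker(\bG(\mathcal{O})\to \bG(\mathcal{O}/\fk{p}^m))$.
We mark with a prime the objects attached to a second local field $F'$.
According to Kazhdan \cite{Kaz}, there is an isomorphism of Hecke algebras
\begin{equation}\label{eqn:Kaz}
\cH(\bG(F),K_m)\cong \cH(\bG(F'),K'_m)
\end{equation}
if $\mathcal{O}/\fk{p}^l\cong \mathcal{O}'/\fk{p}'^l$ for sufficiently large $l\geq m$; see \cite{How2,Gan} for refinements.
For $\QQ_p$ and $\mathbb{F}_p((t))$ the assumption already fails at $l=2$.
Kazhdan's map matches double cosets, and no such map can exist in general, since the groups $K_0/K_m$ and $K'_0/K'_m$ need not be isomorphic.

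Our main result is that (\ref{eqn:Kaz}) holds nevertheless.
Put $\Lambda=\overline{\ZZ}[1/p]$, and let $W$ be the Weyl group of $\bG$.
\begin{thm}(Theorem \ref{thm:main})\label{thm:A}
Let $F$ and $F'$ be non-archimedean local fields with the same residue field, of odd characteristic $p\nmid |W|$.
There is an isomorphism of $\Lambda$-algebras
\[
C_c^\infty(\bG(F),\Lambda)\cong C_c^\infty(\bG(F'),\Lambda)
\]
sending the idempotent $e_{K_m}$ to $e_{K'_m}$ for every $m\geq 1$.
In particular, (\ref{eqn:Kaz}) holds for all $m\geq1$, with coefficients in any commutative $\Lambda$-algebra.
\end{thm}
Some condition on $p$ is necessary, and so are roots of unity in the coefficients, see Remark \ref{rmk:sharp}.
The isomorphism comes from an equivalence of categories which respects the whole Moy--Prasad filtration:
\begin{thm}(Corollary \ref{cor:mult})
In the same setting, let $C$ be an algebraically closed field of characteristic different from $p$.
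There is an equivalence $\Rep_C(\bG(F))\simeq \Rep_C(\bG(F'))$ which preserves the multiplicity of every character of every quotient $G_{x,t}/G_{x,t+}$ with $t>0$.
In particular, it preserves $\dim \pi^{K_m}$ for all $m\geq 1$.
\end{thm}

Unlike \cite{Ban}, we do not connect the two fields by a family.
We construct a model of the category of representations in which $F$ does not appear.
Let $k$ be the residue field.
A point $x$ of the building defines an $\RR/\ZZ$-grading of $\mathrm{Lie}(\bG_k)$.
We call a finite family of commuting semisimple elements, placed in negative degrees, a polar part at $x$.
Polar parts form a category $\cP$ which depends only on $\bG_k$.
\begin{thm}(Theorem \ref{thm:model})\label{thm:C}
The category $\Rep_\Lambda(\bG(F))$ is equivalent to the category of cartesian functors from $\cP$ to $\Lambda$-modules.
\end{thm}
The main input for Theorem \ref{thm:C} is the reduction to depth zero of Dat and Fintzen \cite{DF}.
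Theorem \ref{thm:C} gives only a Morita equivalence.
Such equivalences were known for $\mathrm{GL}_n$ with complex coefficients, see \cite{Kar,Rep}.
To obtain Theorem \ref{thm:A}, we have to determine the projective modules $\ind_{K_m}^{\bG(F)}\Lambda$ in the model up to isomorphism.
We decompose them into modules of depth zero on twisted Levi subgroups, by an algorithm which runs inside $\bG_k$.

The algorithm follows the descent which Waldspurger \cite{Wal} and DeBacker \cite{DeB} use for invariant distributions.
That descent divides by powers of $|k|$, which is not possible for modules.
We avoid all divisions by weighting each module with the covolume of its stabilizer.
We also continue the descent past the non-nilpotent cosets, using a correspondence which goes back to Howe \cite{How1}.

Our isomorphism depends on choices, and we do not claim that it preserves supports.
We do not know whether it lifts to categories of sheaves as in \cite{Ban}.

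\subsection*{Notations}
Let $\bG$ be split over $\ZZ$, with split maximal torus $\bT$ and root system $\Phi$.
Put $n=|W|$, and $r_i=i/n$ for integers $i\geq 0$.
Let $k$ be a finite field of odd characteristic $p\nmid n$.
Fix a perfect invariant symmetric bilinear form $\langle\,,\rangle$ on $\mathrm{Lie}(\bG)$ over $\ZZ_{(p)}$, see \cite[\S4]{AR}.

Let $F$ be a local field with residue field $k$, uniformizer $\varpi$ and normalized valuation $v$.
Fix a character $\psi$ of $F$ which is trivial on $\fk{p}$ and induces a given non-trivial character of $k$.
Put $G=\bG(F)$, $\fk{g}=\mathrm{Lie}(\bG_F)$ and $\sg=\mathrm{Lie}(\bG_k)$.
We use the same letter for an algebraic subgroup and its rational points.
A twisted Levi subgroup is a subgroup which becomes a Levi subgroup over $\overline{F}$.

We regard $\Lambda$ as a subring of $\mathbb{C}$, and write $\cH(-)$ for Hecke algebras over $\Lambda$ and $\ind$ for compact induction.
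Let $U$ be a pro-$p$ group.
Since $\Lambda$ is a B\'ezout domain, $\cH(U)$ is a direct sum of matrix algebras over $\Lambda$.
Thus every finite dimensional smooth complex representation of $U$ has a $\Lambda$-form which is unique up to isomorphism, and we do not distinguish the two.
We identify the central idempotents of $\cH(U)$ with the finite sets of irreducible representations of $U$.

\section{Buildings and polar parts}
\subsection{Review on Moy--Prasad filtrations}\label{ssc:review}
Let $\cB$ be the extended building of $G$, and $\cA=X_*(\bT)\otimes\RR$ the standard apartment.
We write $G_x$ for the stabilizer of $x\in\cB$, and $G_{x,t}$, $\fk{g}_{x,t}$ for the Moy--Prasad filtrations.
Put $G_x^+=G_{x,0+}$.
We write $x\leq y$ if $x$ lies in the closure of the facet of $y$ in $\cB$.
In this case $G_x^+\subset G_y^+\subset G_{y,0}\subset G_{x,0}$.

Put $\sg_{x,t}=\fk{g}_{x,t}/\fk{g}_{x,t+}$.
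Its elements are also regarded as subsets of $\fk{g}$.
We identify $\sg_{x,t}$ with $\sg_{x,t+1}$ by $\varpi$, and obtain a Lie algebra $\sg_x=\bigoplus_{t\in\RR/\ZZ}\sg_{x,t}$ over $k$.
For $x\in\cA$, deleting the powers of $\varpi$ gives identifications
\begin{equation}\label{eqn:graded}
\sg_x=\sg,\qquad \sg_{x,t}=\bigoplus_{\alpha\in\Phi\cup\{0\},\ \alpha(x)\in t+\ZZ}\sg_\alpha,\qquad G_{x,0}/G_x^+=\sG_x.
\end{equation}
Here $\sG_x\subset\bG_k$ is the connected reductive subgroup containing $\bT_k$ whose roots are those with $\alpha(x)\in\ZZ$.
It acts on $\sg_x$ by the adjoint action.
By conjugation, semisimple and nilpotent elements of $\sg_x$ are defined for all $x\in\cB$.

We use the following standard facts, see \cite{MP,Adl,AD,Yu}.
Let $H$ be a twisted Levi subgroup, with Lie algebra $\fk{h}$ and graded pieces $\mathsf{h}_{x,t}$.
\begin{itemize}
\item[(F1)] Every maximal torus of $G$ is split by an extension whose Galois group embeds in $W$.
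Hence it is tame, and the jumps of its filtration lie in $\frac1n\ZZ$.
The building $\cB(H)$ is a convex subset of $\cB$.
For $x\in\cB(H)$ we have $H_{x,t}=H\cap G_{x,t}$ if $t>0$, and the decomposition $\fk{g}=\fk{z}(\fk{h})\oplus\fk{h}_\der\oplus\fk{h}^\perp$ is compatible with the filtration at $x$.
\item[(F2)] For $t>0$, there are equivariant isomorphisms $H_{x,t/2+}/H_{x,t+}\cong\fk{h}_{x,t/2+}/\fk{h}_{x,t+}$, compatible with changes of $H$, $x$ and $t$.
Through $\psi\langle\,,\rangle$, the characters of this group correspond to the cosets in $\fk{h}_{x,-t}/\fk{h}_{x,-t/2}$, and those of $H_{x,t}/H_{x,t+}$ to the cosets $X\in\mathsf{h}_{x,-t}$.
Two characters of the same kind and the same $t$, at two points, agree on the intersection of their domains if and only if the cosets meet.
\item[(F3)] The semisimple part of an element of $\fk{h}_{x,t}$ is $H(\overline F)$-conjugate to an element of valuation $\geq t$ in a Cartan subalgebra.
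An element of $\fk{g}_{x,t}\cap\fk{g}_{y,t+}$ has nilpotent image in $\sg_{x,t}$.
\item[(F4)] (\cite{Ste}) The centralizer in $\bG_{\overline k}$ of a family of commuting semisimple elements of $\sg\otimes\overline k$ is a Levi subgroup.
In particular, it is smooth and connected.
\end{itemize}
We write $e^H_{x,t,X}\in\cH(H_{x,t})$ for the idempotent of the character given by $X\in\mathsf{h}_{x,-t}$.
It is central in $\cH(H_x^+)$.

\subsection{The category of polar parts}
For a twisted Levi subgroup $H$, let $\cE_H$ be the category whose objects are the points of $\cB(H)$, with
\[
\Hom(y,x)=\{h\in H\mid x\leq hy\}/H_y^+.
\]
The composition is the multiplication.
For a morphism $g\colon y\to x$ of $\cE_G$, put $\mathsf{U}(g)=G_{gy}^+/G_x^+$.
We say that $g$ \emph{links} $Y\in\sg_{y,t}$ to $X\in\sg_{x,t}$ if the cosets $gY$ and $X$ meet.
\begin{lemm}\label{lemm:indep}
Under (\ref{eqn:graded}), the full subcategory of $\cE_G$ on $\cA$, the subgroups $\mathsf{U}(g)\subset\sG_x\subset \mathrm{Aut}(x)$ and the linking relation do not depend on $F$.
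\end{lemm}
\begin{proof}
The group $\cN=N_G(\bT)/\bT(F)_{0+}=X_*(\bT)\rtimes N_{\bG}(\bT)(k)$ does not depend on $F$.
Neither do its action on $\cA$, the image $\cN_x\subset\cN$ of $N_G(\bT)\cap G_{x,0}$, and the map $\cN_x\to\sG_x$.
It acts on $\sg$ and on the groups $\sG_x$ through $N_{\bG}(\bT)(k)$.
For $x\leq z$ in $\cA$, the group $G_{z,0}/G_x^+$ is the parabolic subgroup $\sG_z\ltimes\mathsf{U}_{x,z}$ of $\sG_x$ defined by $z-x$.

Since $G_{x,0}$ is transitive on the apartments containing $x$, every morphism $y\to x$ has the form $a\nu$, with $a\in\sG_x$, $\nu\in\cN$ and $x\leq\nu y$.
We have $a\nu=a_1\nu_1$ if and only if $\nu_1\nu^{-1}\in\cN_x$ and $a^{-1}a_1\nu_1\nu^{-1}\in\mathsf{U}_{x,\nu y}$.
The composition is $(a\nu)(a_1\nu_1)=(a\cdot{}^\nu a_1)(\nu\nu_1)$, and $\mathsf{U}(a\nu)={}^a\mathsf{U}_{x,\nu y}$.
Finally, grade $\sg$ by the weights of $\nu y-x$.
Looking at each root space, we see that $a\nu$ links $Y$ to $X$ if and only if $\nu Y$ has weights $\leq0$, $a^{-1}X$ has weights $\geq0$, and their components of weight $0$ agree.
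\end{proof}
\begin{defi}
A \emph{polar part} is a pair $(x,\bs)$, where $x\in\cB$ and $\bs=(s_i)_{i\geq1}$ is a family of commuting semisimple elements $s_i\in\sg_{x,-r_i}$, almost all zero.
A morphism $(y,\bs')\to(x,\bs)$ is a morphism $g\colon y\to x$ of $\cE_G$ which links $s'_i$ to $s_i$ for every $i$.
\end{defi}
We will see in Proposition \ref{prop:standard} that these morphisms are closed under composition.
Write $\cP$ for the resulting category.
\begin{defi}
A functor $\mathbb{V}$ from $\cP$ to $\Lambda$-modules is \emph{cartesian} if every morphism $g\colon(y,\bs')\to(x,\bs)$ maps $\mathbb{V}(y,\bs')$ isomorphically onto the invariants in $\mathbb{V}(x,\bs)$ of the stabilizer of $\bs$ in $\mathsf{U}(g)$.
Write $\Cart(\cP)$ for the category of cartesian functors.
\end{defi}
Every polar part is isomorphic to one with $x\in\cA$.
By Lemma \ref{lemm:indep}, the category $\Cart(\cP)$ depends only on $\bG_k$.

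\subsection{Nilpotent elements}
\begin{lemm}\label{lemm:cochar}
Let $(x,\bs)$ be a polar part with $x\in\cA$, and $\mathsf{m}\subset\sg$ the centralizer of $\bs$.
Let $X\in\mathsf{m}\cap\sg_{x,-t}$ be nilpotent.
There is a cocharacter $\lambda$ of $\sG_x$ over $k$ with the following properties.
\begin{enumerate}
\item $\lambda$ fixes $\bs$, and $X$ has weight $2$.
\item The weight spaces satisfy $[\mathsf{m}(j),X]=\mathsf{m}(j+2)$ for $j\geq1$.
\item The centralizer of $(\bs,X)$ in $\bG_k$ lies in the parabolic subgroup defined by $\lambda$.
\end{enumerate}
\end{lemm}
\begin{proof}
If $X=0$, take $\lambda$ trivial.
Otherwise let $\mathsf{M}\subset\bG_k$ be the centralizer of $\bs$.
It is connected reductive by (F4), and $p$ is very good for it.
We use the following results from \cite[\S5]{Jan} and \cite{McN}.
There is a cocharacter $\lambda_0$ of $\mathsf{M}$ over $k$ associated to $X$.
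Every associated cocharacter satisfies (i)--(iii).
The group $Z_{\mathsf{M}}(X)$ is smooth, and its unipotent radical $\mathsf{R}$ acts simply transitively on the associated cocharacters.

Let $\mathsf{N}$ be the stabilizer of the line $kX$ in the normalizer of $\mathsf{M}$.
Its Lie algebra has dimension $1+\dim Z_{\mathsf{M}}(X)$, so it is smooth.
Hence $\mathsf{N}=Z_{\mathsf{N}}(\lambda_0)\ltimes\mathsf{R}$.
Let $\mathsf{D}\subset\bT_k$ be the diagonalizable group with character group $X^*(\bT)/\{\chi\mid\chi(x)\in\ZZ\}$.
It acts on each $\sg_{x,a}$ by a character, so $\mathsf{D}\subset\mathsf{N}$.
By \cite[XVII, 5.1.1]{SGA3}, an $\mathsf{R}(k)$-conjugate of $\mathsf{D}$ lies in $Z_{\mathsf{N}}(\lambda_0)$.
Thus some associated cocharacter over $k$ commutes with $\mathsf{D}$.
It factors through the connected centralizer $\sG_x$ of $\mathsf{D}$.
\end{proof}

\section{Generic characters}
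In this section, $M$ is a twisted Levi subgroup of $G$, and $r>0$.
\subsection{Generic pairs}
Let $L\subset M$ be a twisted Levi subgroup, and $\phi$ a character of $L$ inflated from a character of depth $\leq r$ of $(L/L_\der)(F)$.
The restrictions $\phi|_{L_{x,r}}$, for $x\in\cB(L)$, are given by one element $\Gamma\in\fk{z}(\fk{l})_{-r}$, unique modulo $\fk{z}(\fk{l})_{-r+}$.
Its image $\overline\Gamma\in\sg_{x,-r}$ is semisimple.
Every $\Gamma\in\fk{z}(\fk{l})_{-r}$ arises from some $\phi$.
\begin{defi}(cf.\ \cite[\S8, \S9]{Yu})
We call $(L,\phi)$ a \emph{generic pair of level $r$} in $M$ if $v(d\alpha(\Gamma))=-r$ for all roots $\alpha$ of $M$ which are not roots of $L$.
The case $L=M$ is allowed.
\end{defi}
Fix a generic pair, and write $\fk{m}=\fk{l}\oplus\fk{c}$ for the orthogonal decomposition.
Put $\fk{l}_{-r+}=\bigcup_{y\in\cB(L)}\fk{l}_{y,-r+}$.
The next two lemmas are variants of known results.
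\begin{lemm}(cf.\ \cite[\S8]{Yu}, \cite[\S2]{KM})\label{lemm:good}
Let $x\in\cB(L)$, and let $Z\in\fk{l}_{x,-r}$ have image $\overline\Gamma+N$ with $N$ nilpotent.
Let $a>0$.
\begin{enumerate}
\item Every element of $Z+\fk{m}_{x,a-r}$ is $M_{x,a}$-conjugate to an element of $Z+\fk{l}_{x,a-r}$.
\item If $u\in M_x^+$ and $uZ\in\fk{l}+\fk{m}_{x,a-r}$, then $u\in M_{x,a}L_x^+$.
\end{enumerate}
Moreover, for any $Z\in\Gamma+\fk{l}_{-r+}$ the following hold.
\begin{enumerate}
\setcounter{enumi}{2}
\item If $g\in M$ and $gZ\in\Gamma+\fk{l}_{-r+}$, then $g\in L$.
\item If $y\in\cB(M)$ and $Z\in\fk{m}_{y,-r}$, then $y\in\cB(L)$, and $Z-\Gamma$ has nilpotent image in $\sg_{y,-r}$.
\end{enumerate}
\end{lemm}
\begin{proof}
Since $N$ commutes with $\overline\Gamma$, the map $\mathrm{ad}(Z)\colon\fk{c}_{x,b}\to\fk{c}_{x,b-r}$ is bijective for every $b$.
If $u\in M_{x,b}$ with $b>0$ corresponds to $Y\in\fk{m}_{x,b}$, then $uZ\equiv Z+[Y,Z]$ modulo $\fk{m}_{x,(b-r)+}$.
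Now (i) follows by successive approximation.
For (ii), suppose $u=u_1l$ with $u_1\in M_{x,b}$, $l\in L_x^+$ and $0<b<a$.
The congruence for $u_1$ and $lZ$ shows that $u_1\in M_{x,b+}L_x^+$, and we conclude by induction on $b$.

For (iii), we work over $\overline F$ and pass to semisimple parts.
By (F3), we may assume that $Z$ and $gZ$ lie in a Cartan subalgebra of $\fk{l}$, and differ from $\Gamma$ by elements of valuation $>-r$.
The connected centralizer of $Z$ lies in $L$.
So we may assume that $g$ normalizes the Cartan subalgebra.
Then $g$ fixes the leading term of $\Gamma$, and it lies in $L$ by (F4).

In (iv), the second assertion follows from (F3).
For the first, we may extend scalars tamely, so that $L$ is a Levi factor of a parabolic subgroup $LV$ of $M$.
Write $y=wz$ with $w\in V$ and $z\in\cB(L)$.
Then $w^{-1}Z\in\fk{m}_{z,-r}$.
Its $\fk{l}$-component is $Z$, so $Z\in\fk{l}_{z,-r}$ and $\mathrm{ad}(Z)\colon\fk{c}_{z,0}\to\fk{c}_{z,-r}$ is bijective.
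Filter $V$ by the weights of a central cocharacter of $L$ defining it.
If $Y$ is the leading term of $w$, then $[Y,Z]\in\fk{c}_{z,-r}$, hence $Y\in\fk{c}_{z,0}$.
By induction along the filtration, $w\in M_{z,0}$.
Thus $y=z$.
\end{proof}
\begin{lemm}\label{lemm:exist}
Let $x\in\cB(M)$.
\begin{enumerate}
\item Suppose that $X\in\mathsf{m}_{x,-r}$ is not nilpotent.
Then $r\in\frac1n\ZZ$, and there is a generic pair $(L,\phi)$ of level $r$ such that $x\in\cB(L)$ and $X=\overline\Gamma+N$ with $N\in\mathsf{l}_{x,-r}$ nilpotent.
This is the Jordan decomposition of $X$.
\item Let $(L_1,\phi_1)$, $(L_2,\phi_2)$ be generic pairs of level $r$ with $x\in\cB(L_1)\cap\cB(L_2)$ and $\overline\Gamma_1=\overline\Gamma_2$ at $x$.
After conjugating one of them by $M_x^+$, we have $L_1=L_2$, and $\phi_1\phi_2^{-1}$ has depth $<r$.
\end{enumerate}
\end{lemm}
\begin{proof}
(i) Lift $X$ to a regular semisimple element $Z$, lying in a Cartan subalgebra $\fk{t}$.
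By (F3), it has valuation exactly $-r$ in $\fk{t}$, so $r\in\frac1n\ZZ$.
By (F4), the roots with $v(d\alpha(Z))>-r$ are the roots of a twisted Levi subgroup $L$.
Let $\Gamma$ be the component of $Z$ in $\fk{z}(\fk{l})$.
The Cartan matrix of $L$ is invertible modulo $p$, so $Z-\Gamma\in\fk{t}_{-r+}$.
Thus $\Gamma$ comes from a generic pair, and Lemma \ref{lemm:good} (iv) applies.

(ii) By Lemma \ref{lemm:good} (i), we may assume $\Gamma_2\in\Gamma_1+\fk{l}_{1,x,-r+}$.
Then $L_2\subset L_1$ by Lemma \ref{lemm:good} (iii).
Both groups have the dimension of the centralizer of $\overline\Gamma_1$ in $\mathsf{m}_x$, so they are equal, and $\Gamma_1-\Gamma_2\in\fk{z}(\fk{l}_1)_{-r+}$.
\end{proof}

\subsection{Howe's correspondence}
For $x\in\cB(L)$, consider the groups of \cite[\S2]{Yu}
\[
J_x=(L,M)_{x,(r+,\,r/2+)}\subset\wt J_x=(L,M)_{x,(r,\,r/2)}.
\]
Here the first index is the depth along $\fk{l}$, and the second is the depth along $\fk{c}$.
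Both groups are normalized by $L_x$.
The group $\wt J_x/J_x$ is a central extension of $\fk{c}_{x,r/2}/\fk{c}_{x,r/2+}$ by $L_{x,r}/L_{x,r+}$, and $L_x^+$ acts trivially on it.
For $x,y\in\cB(L)$, we have
\begin{equation}\label{eqn:inter}
L_x^+J_x\cap L_y^+J_y=(L_x^+\cap L_y^+)(J_x\cap J_y).
\end{equation}
Indeed, take a maximal torus of $L$ whose apartment contains $x$ and $y$.
Over its splitting field both sides are the same product of root subgroups, and the equality descends by the vanishing of Galois cohomology in \cite[\S2]{Yu}.
Genericity is not used here.

We call an irreducible representation $\rho$ of $L_x^+$ \emph{shallow} if $L_{x,r+}$ acts trivially and $L_{x,r}$ acts through a nilpotent element $N\in\mathsf{l}_{x,-r}$.
We then regard $\phi\rho$ as a representation of $L_x^+J_x$ which is trivial on $J_x$.
\begin{prop}(cf.\ \cite{How1,Adl})\label{prop:Howe}
For shallow $\rho$, there is a unique irreducible representation $\sY_x(\rho)$ of $M_x^+$ containing $\phi\rho$.
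For each nilpotent $N$, the map $\sY_x$ is a bijection from the irreducible representations of $L_x^+$ lying over $N$ to those of $M_x^+$ lying over $\overline\Gamma+N$.
Moreover,
\begin{equation}\label{eqn:dim}
\dim\sY_x(\rho)=[\fk{c}_{x,0+}:\fk{c}_{x,r}]^{1/2}\dim\rho.
\end{equation}
\end{prop}
\begin{proof}
Put $X=\overline\Gamma+N$.
Let $\fk{X}$ be the set of characters of $M_{x,r/2+}/M_{x,r+}$ extending $X$, and $\fk{X}_L$ the subset of those trivial on $J_x$.
The latter are the characters represented by elements of $\fk{l}$.
By Lemma \ref{lemm:good} (i) and (ii), the set $\fk{X}$ is the disjoint union of the translates of $\fk{X}_L$ by $M_x^+/L_x^+\wt J_x$.
Hence induction is an equivalence from the representations of $L_x^+\wt J_x/J_x$ over $X$ to those of $M_x^+$ over $X$.
Its inverse takes $J_x$-invariants.

The form $\langle X,[\,,]\rangle$ is a perfect pairing between the graded pieces of $\fk{c}$ in degrees $a$ and $r-a$.
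In particular, $\wt J_x/J_x$ has a unique irreducible representation $\omega$ over $X$.
The group $L_x^+\wt J_x/J_x$ is a central product, so its irreducible representations over $X$ are the $\phi\rho\otimes\omega$.
This gives the bijection, and the pairing gives (\ref{eqn:dim}).
\end{proof}
We call a central idempotent $e$ of $\cH(L_x^+)$ shallow if it consists of shallow representations.
Then $\sY_x(e)$ is a central idempotent of $\cH(M_x^+)$.
The proposition says that
\begin{equation}\label{eqn:jump}
\sY_x(e^L_{x,r,N})=e^M_{x,r,\overline\Gamma+N}.
\end{equation}
The following proposition allows us to move the point $x$.
\begin{prop}\label{prop:move}
Let $x\leq y$ be points of $\cB(L)$.
Let $e\in\cH(L_x^+)$ be an idempotent which is central in $\cH(L_y^+)$, and shallow both at $x$ and at $y$.
Then
\[
\sY_y(e)=\sum_{u\in M_y^+/L_y^+M_x^+}{}^u\sY_x(e),
\]
and the summands are orthogonal.
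\end{prop}
\begin{proof}
The representations in ${}^u\sY_x(e)$ lie over elements with semisimple part $u\overline\Gamma$.
The stabilizer of $\overline\Gamma$ in $M_x$ is $L_xM_x^+$, by Lemma \ref{lemm:good} (i) and (iii).
Hence the summands are orthogonal, and their sum $f$ is a central idempotent of $\cH(M_y^+)$.

Let $\rho'$ be an irreducible representation of $L_y^+$ in $e$, and $\rho$ a constituent of $\rho'|_{L_x^+}$.
By (\ref{eqn:inter}), the identity element intertwines $\phi\rho$ on $L_x^+J_x$ with $\phi\rho'$ on $L_y^+J_y$.
Their inductions to $M_x^+$ and $M_y^+$ are isotypic by Proposition \ref{prop:Howe}.
So Mackey's formula shows that $\sY_y(\rho')$ contains $\sY_x(\rho)$.
Therefore $\sY_y(e)\leq f$.

It remains to compare ranks.
Put $d_x=[\fk{c}_{x,0+}:\fk{c}_{x,r}]$ and
\[
b=[M_y^+:L_y^+M_x^+]=[\fk{c}_{y,0+}:\fk{c}_{x,0+}].
\]
Let $c$ be the rank of $\cH(L_y^+)e$.
By (\ref{eqn:dim}), the ranks of $\cH(M_y^+)\sY_y(e)$ and $\cH(M_y^+)f$ are $d_yc$ and $b^2d_xc$, respectively.
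Using $\mathrm{ad}(\Gamma)$ and then duality, we get $[\fk{c}_{x,r}:\fk{c}_{y,r}]=[\fk{c}_{x,0}:\fk{c}_{y,0}]=b$.
Thus $d_y=b^2d_x$.
\end{proof}
\begin{lemm}(cf.\ \cite[\S9]{Yu})\label{lemm:intertwine}
Let $x,y\in\cB(L)$, and let $\rho$, $\rho'$ be irreducible representations of $L_x^+/L_{x,r}$, $L_y^+/L_{y,r}$.
If $\sY_x(\rho)$ and $\sY_y(\rho')$ intertwine in $M$, then $\rho$ and $\rho'$ intertwine in $L$.
\end{lemm}
\begin{proof}
Some $g\in M$ intertwines $(L_x^+J_x,\phi\rho)$ with $(L_y^+J_y,\phi\rho')$.
Restrict to $M_{x,r/2+}$ and $M_{y,r/2+}$.
By (F2), there are $Z\in\Gamma+\fk{l}_{x,-r+}$ and $Z'\in\Gamma+\fk{l}_{y,-r+}$ such that $Z+\fk{m}_{x,-r/2}$ meets $g(Z'+\fk{m}_{y,-r/2})$.
By Lemma \ref{lemm:good} (i) and (iii), we get $g\in M_{x,r/2}LM_{y,r/2}$.
The group $M_{x,r/2}\subset L_x^+\wt J_x$ normalizes $(L_x^+J_x,\phi\rho)$, and similarly at $y$.
So we may take $g\in L$.
\end{proof}

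\section{A model for the category of representations}
\subsection{Data and their polar parts}
\begin{defi}
A \emph{datum} is a sequence $\Psi=(G^i,\phi_i)_{i\geq1}$, where $(G^i,\phi_i)$ is a generic pair of level $r_i$ in $G^{i+1}$, and $(G^i,\phi_i)=(G,1)$ for large $i$.
We write $\Gamma_i$ for the element attached to $\phi_i$, and put $H=H_\Psi=G^1$.
The \emph{polar part of $\Psi$} at $x\in\cB(H)$ is $(x,(\overline\Gamma_i)_i)$.
The \emph{truncation} $\Psi^{\geq i}$ is obtained by replacing $(G^j,\phi_j)$ with $(G^i,1)$ for $j<i$.
\end{defi}
Note that $\phi_i=1$ forces $G^i=G^{i+1}$.
The centralizer of $(\overline\Gamma_j)_{j\geq i}$ in $\sg_x$ is the graded Lie algebra $\sg^i_x$ of $G^i$.
\begin{lemm}\label{lemm:lift}
Let $(x,\bs)$ be the polar part of $\Psi$ at $x$.
\begin{enumerate}
\item Let $(y,\bs')$ be a polar part such that the cosets $s_i$ and $s'_i$ meet for all $i$.
Then $(y,\bs')$ is the polar part of ${}^u\Psi$ at $y$, for some $u\in G_x^+$.
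\item If $g\in G$ and $(x,\bs)$ is also the polar part of ${}^g\Psi$ at $x$, then $g\in G_x^+H$.
\end{enumerate}
\end{lemm}
\begin{proof}
We use descending induction on $i$.
For (i), suppose that $y\in\cB(G^{i+1})$ and $s'_j=\overline\Gamma_j$ for $j>i$.
Then $s'_i\in\sg_y^{i+1}$.
By orthogonal projection, the cosets $s_i$ and $s'_i$ have a common element $Z\in\fk{g}^{i+1}$.
By Lemma \ref{lemm:good} (i), after conjugating $\Psi$ by $G^{i+1}_{x,0+}$ we have $Z\in\Gamma_i+\fk{g}^i_{x,-r_i+}$.
By Lemma \ref{lemm:good} (iv), we get $y\in\cB(G^i)$, and $s'_i-\overline\Gamma_i$ is a nilpotent element commuting with $\overline\Gamma_i$.
It vanishes since $s'_i$ is semisimple.

For (ii), suppose $g\in G^{i+1}$.
After multiplying $g$ on the left by an element of $G^{i+1}_{x,0+}$, we have $g\Gamma_i\in\Gamma_i+\fk{g}^i_{x,-r_i+}$.
Then $g\in G^i$ by Lemma \ref{lemm:good} (iii).
\end{proof}
\begin{prop}\label{prop:standard}
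\begin{enumerate}
\item The polar parts of the conjugates of a datum $\Psi$ form a connected component of $\cP$.
Taking the polar parts of $\Psi$ is an equivalence from $\cE_H$ to this component.
\item There is a set of data, stable under conjugation and truncation, with the following properties.
Each component of $\cP$ comes from exactly one conjugacy class in the set, and $\phi_i=1$ whenever $\overline\Gamma_i=0$.
\end{enumerate}
In particular, $\cP$ is a category.
\end{prop}
\begin{proof}
(i) Any two points of $\cB(H)$ are joined by a zigzag of relations $\leq$ inside $\cB(H)$.
With Lemma \ref{lemm:lift} (i), this gives the first assertion.
Every morphism of $\cE_H$ links the polar parts, because $H$ fixes the $\Gamma_i$.
The functor is faithful since $H\cap G_y^+=H_y^+$.
Let $g\colon y\to x$ be a morphism between polar parts of $\Psi$.
By both parts of Lemma \ref{lemm:lift}, we have $g\in G_{gy}^+G_x^+H=G_{gy}^+H$.
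Thus $g\in HG_y^+$, and the functor is full.

(ii) In each component choose an object $(x,\bs)$ with the least number of non-zero entries, and use induction on this number.
For $\bs=0$, take the trivial datum.
Otherwise let $s_j$ be the non-zero entry of least index.
By induction, the polar part obtained by deleting $s_j$ comes from a datum already chosen, whose characters of index $\leq j$ are trivial.
Lemma \ref{lemm:exist} (i), applied to $s_j\in\sg^{j+1}_x$, gives a generic pair $(L,\phi)$ in $G^{j+1}$.
Replace $\phi_j$ by $\phi$, and $G^i$ by $L$ for $i\leq j$.
We add the conjugates of the resulting datum to our set.
\end{proof}
We fix a set as in (ii), and call its members \emph{standard}.
By Lemma \ref{lemm:lift} (ii), a polar part $(x,\bs)$ determines its standard datum up to $G_x^+$-conjugacy, and the stabilizer of $\bs$ in $G_x$ is $H_xG_x^+$.

\subsection{Representations attached to a datum}
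Let $\Psi$ be a datum and $x\in\cB(H)$.
Let $\sY_{\Psi,x}$ be the composite of the maps $\sY_x$ for the pairs $(G^i,\phi_i)$ with $\phi_i\neq1$, in increasing order of $i$.
It is defined on the representations of $H_x^+$ which are shallow for the first of these pairs.
Indeed, the result of the $i$-th step is trivial on $G^{i+1}_{x,r_i+}$, so it is shallow for the later ones.
Applying Proposition \ref{prop:move} repeatedly, we obtain an orthogonal decomposition
\begin{equation}\label{eqn:move}
\sY_{\Psi,y}(e)=\sum_{u\in G_y^+/H_y^+G_x^+}{}^u\sY_{\Psi,x}(e).
\end{equation}
It holds whenever $x\leq y$ in $\cB(H)$, the idempotent $e\in\cH(H_x^+)$ is central in $\cH(H_y^+)$, and both sides are defined.

Let $J^i_x\subset\wt J^i_x$ be the groups attached to $(G^i,\phi_i)$.
Put
\[
K_x^+=H_x^+\prod_iJ_x^i,\qquad \wt K_x=H_x^+\prod_i\wt J_x^i,\qquad \theta_x=\prod_i\hat\phi_i|_{K_x^+}.
\]
Here $\hat\phi_i$ is the extension of $\phi_i|_{G^i_{x,0+}}$ which is trivial on $(G^i,G)_{x,(r_i+,\,r_i/2+)}$.
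These are the pro-$p$ groups and the character of Yu's construction \cite[\S3, \S4]{Yu}.
By (\ref{eqn:inter}), the characters $\theta_x$ and $\theta_y$ agree on $K_x^+\cap K_y^+$.

Let $\rho$ be an irreducible representation of $H_x^+/H_{x,r_1}$, extended to $K_x^+$ trivially on the $J^i_x$.
By Proposition \ref{prop:Howe} and induction in stages,
\begin{equation}\label{eqn:unique}
\text{$\sY_{\Psi,x}(\rho)$ is the only irreducible representation of $G_x^+$ containing $\theta_x\rho$.}
\end{equation}
Put $\zeta_x=\zeta_{\Psi,x}=\sY_{\Psi,x}(1)$.
By (\ref{eqn:dim}), we have $\dim\sY_{\Psi,x}(\rho)=\dim\zeta_x\cdot\dim\rho$ and
\begin{equation}\label{eqn:dimzeta}
(\dim\zeta_x)^2=\prod_i\prod_{0<a<r_i}[\sg^{i+1}_{x,a}:\sg^i_{x,a}].
\end{equation}
\begin{lemm}\label{lemm:classify}
\begin{enumerate}
\item For every datum, there is a standard datum with the same groups $G^i$ and the same characters $\theta_x$.
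\item If $\Psi,\Psi'$ are standard, and $\zeta_{\Psi,x}$ and $\zeta_{\Psi',y}$ intertwine in $G$, then $\Psi$ and $\Psi'$ are conjugate.
\end{enumerate}
\end{lemm}
\begin{proof}
We use descending induction on $i$.

(i) Suppose that $\Psi^{\geq i+1}$ is standard, and fix $x\in\cB(H)$.
Let $\Psi'$ be a standard datum with the same polar part at $x$ as $\Psi^{\geq i}$.
By Lemma \ref{lemm:lift} (ii), we may assume $\Psi'^{\geq i+1}=\Psi^{\geq i+1}$.
By Lemma \ref{lemm:exist} (ii), we may further assume that $G'^i=G^i$ and that $\delta=\phi_i/\phi'_i$ has depth $\leq r_{i-1}$.
Replace $(\phi_{i-1},\phi_i)$ by $(\phi_{i-1}\delta,\phi'_i)$; for $i=1$, just replace $\phi_1$ by $\phi'_1$.
The result is a datum, since $\Gamma_{i-1}$ changes by a central element of $\fk{g}^i$.
The characters $\theta_y$ do not change, since $\delta$ is trivial on $J_y^{i-1}$, or on $H_y^+$ when $i=1$.
Now $\Psi^{\geq i}$ is standard.

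(ii) Suppose $\Psi^{\geq i+1}=\Psi'^{\geq i+1}$.
By Lemma \ref{lemm:intertwine}, the characters of $G^{i+1}_{x,r_i}$ and $G^{i+1}_{y,r_i}$ given by $\Gamma_i$ and $\Gamma'_i$ intertwine in $G^{i+1}$.
After conjugating $(\Psi',y)$ by $G^{i+1}$, the two cosets meet.
By Lemma \ref{lemm:lift} (i), the standard data $\Psi^{\geq i}$ and $\Psi'^{\geq i}$ define the same component of $\cP$.
Hence they are conjugate.
\end{proof}

\subsection{Reduction to depth zero}
Let $\Rep^0_\Lambda(H)$ be the category of smooth representations generated by their $H_x^+$-invariants for $x\in\cB(H)$.
We quote two theorems.
\begin{thm}(\cite[Main result (Take 2)]{DF})\label{thm:DF}
There are a decomposition $\Rep_\Lambda(G)=\prod_b\Rep^b_\Lambda(G)$ and, for each $b$, a datum $\Psi_b$ and a $\Lambda$-linear equivalence
\[
\cI\colon\Rep_\Lambda^0(H)\overset{\sim}{\longrightarrow}\Rep^b_\Lambda(G),\qquad H=H_{\Psi_b},
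\]
with the following property.
For $x\in\cB(H)$, the irreducible representation of $\wt K_x$ containing $\theta_x$ has an extension $\kappa_x$ to $H_x\wt K_x$ such that
\[
\cI(\ind_{H_x}^H\rho)\cong\ind_{H_x\wt K_x}^G(\kappa_x\otimes\rho)
\]
for every $\Lambda$-representation $\rho$ of $H_x/H_x^+$.
\end{thm}
In \cite{DF}, the index $b$ is a wild inertia parameter with a cohomological invariant.
The datum $\Psi_b$ is the sequence of generic characters attached to it there, filled up with trivial characters.
These characters have $p$-power order and are trivial on the simply connected covers of the derived groups.
Since $p\nmid n$, they are trivial on the derived groups, as our definition requires.
\begin{thm}(\cite{MS,Lan}; see also \cite[\S3]{DF})\label{thm:coef}
The functor $V\mapsto(V^{H_\sigma^+})_\sigma$ is an equivalence from $\Rep_\Lambda^0(H)$ to the category of $H$-equivariant coefficient systems $(V_\sigma)$ on the facets of the building of $H$ such that, for $\sigma\subset\overline\tau$, the map $V_\tau\to V_\sigma$ is an isomorphism onto the $H_\tau^+$-invariants.
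\end{thm}
\begin{thm}\label{thm:model}
There is a $\Lambda$-linear equivalence $\Rep_\Lambda(G)\simeq\Cart(\cP)$.
\end{thm}
\begin{proof}
By Lemma \ref{lemm:classify} (i), we may take the data $\Psi_b$ standard.
The induction $\wt\zeta_x$ of $\kappa_x$ to $H_xG_x^+$ extends $\zeta_x$, by (\ref{eqn:unique}) and a comparison of dimensions.
Let $H_x^+\subset P\subset H_x$, and let $\rho$ be a representation of $P/H_x^+$.
The projection formula gives
\begin{equation}\label{eqn:DF}
\cI(\ind_P^H\rho)\cong\ind_{PG_x^+}^G(\wt\zeta_x\otimes\rho).
\end{equation}
In particular, the modules $\ind_{G_x^+}^G\zeta_{\Psi_b,x}$ generate $\Rep^b_\Lambda(G)$.
So distinct $b$ give non-conjugate data.
For any standard $\Psi$, the module $\ind_{G_x^+}^G\zeta_{\Psi,x}$ is non-zero, so it receives a non-zero map from one of these generators.
By Lemma \ref{lemm:classify} (ii), the datum $\Psi$ is conjugate to some $\Psi_b$.
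Thus the indices $b$ correspond bijectively to the components of $\cP$.

By Proposition \ref{prop:standard}, the component of $\Psi_b$ is equivalent to $\cE_H$.
For a morphism $h\colon y\to x$ of $\cE_H$, the stabilizer of the polar part in $\mathsf{U}(h)$ is $H_{hy}^+/H_x^+$.
The facets of $\cB$ cut out a polyhedral subdivision of the building of $H$.
Hence a cartesian functor on the component is the same as a coefficient system as in Theorem \ref{thm:coef}, but on this subdivision.
Its transition maps inside one facet of the building of $H$ are isomorphisms.
It is therefore a cosheaf on $\cB(H)$ constructible for those facets, that is, a coefficient system on them.
So the cartesian functors on the component form a category equivalent to $\Rep^0_\Lambda(H)$.
We compose with $\cI$ and take the product over $b$.
\end{proof}
By construction, if $\cI(V)$ corresponds to $\mathbb{V}$ and $(x,\bs)$ is the polar part of $\Psi_b$ at $x$, then
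\begin{equation}\label{eqn:value}
\mathbb{V}(x,\bs)=V^{H_x^+}
\end{equation}
as representations of $H_x/H_x^+$.

\section{The proof of main theorem}
Put $\cH=\cH(G)$.
In this section all points lie in $\cA$, and we use (\ref{eqn:graded}).
\subsection{States and their projective modules}
\begin{defi}
A \emph{state} is a quadruple $\xi=(x,\bs,t,X)$, where $(x,\bs)$ is a polar part with $x\in\cA$, $t>0$, and $X\in\sg_{x,-t}$ commutes with $\bs$, such that at least one of the following holds:
\begin{itemize}
\item[(I)] $s_i=0$ for all $r_i\leq t$;
\item[(II)] $s_i=0$ for all $r_i<t$, and $X$ is nilpotent.
\end{itemize}
We call $t$ the level of $\xi$.
\end{defi}
The set of states does not depend on $F$.
For a state $\xi$, choose a standard datum $\Psi$ with polar part $(x,\bs)$ and put
\[
e(\xi)=\sY_{\Psi,x}(e^H_{x,t,X})\in\cH(G_x^+).
\]
This does not depend on the choice, and $e(g\xi)={}^ge(\xi)$ for $g\in G_{x,0}$.
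Let $S(\xi)$ be the stabilizer of $\xi$ in $G_{x,0}$.
The groups $K_0$ and $G_{x,0}$ have conjugate pro-$p$ Sylow subgroups, so
\[
\mu(\xi):=\frac{\vol(K_0)}{\vol(S(\xi))}=\frac{|\bG(k)|_{p'}}{|\sG_x(k)|_{p'}}\,[G_{x,0}:S(\xi)].
\]
Since $\sG_x$ is a subgroup of $\bG_k$, this is a positive integer.
It does not depend on $F$.
Put
\[
Q(\xi)=(\cH e(\xi))^{\oplus\mu(\xi)}.
\]
Our aim is to show that the image of $Q(\xi)$ in $\Cart(\cP)$ does not depend on $F$.
\begin{lemm}\label{lemm:jordan}
Let $\xi=(x,\bs,t,X)$ be a state with $X$ not nilpotent, and $X=s+N$ its Jordan decomposition.
Then $t=r_j$ for some $j$.
Let $\bs'$ be obtained from $\bs$ by inserting $s$ as the $j$-th entry.
Then $\xi'=(x,\bs',t,N)$ is a state of type (II), and $Q(\xi)\cong Q(\xi')$.
\end{lemm}
\begin{proof}
By Lemma \ref{lemm:exist} (i), we have $t=r_j$ and $\xi'$ is a state.
Clearly $S(\xi)=S(\xi')$.
If $\Psi$ is standard with polar part $(x,\bs')$, then $\Psi^{\geq j+1}$ is standard with polar part $(x,\bs)$.
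Hence $e(\xi)=e(\xi')$ by (\ref{eqn:jump}).
\end{proof}

\subsection{Descent}
Decompose $\cA\times\RR$ into cells by the hyperplanes $\alpha(x)\in\ZZ$ for $\alpha\in\Phi$, and $\alpha(x)-t\in\ZZ$ for $\alpha\in\Phi\cup\{0\}$.
Write $(x,t)\preceq(y,u)$ if $(x,t)$ lies in the closure of the cell of $(y,u)$.
For $u>0$, this implies $t\geq0$, $x\leq y$ and
\[
G_{x,t+}\subset G_{y,u+}\subset G_{y,u}\subset G_{x,t}.
\]
Moreover, every coset in $\sg_{y,-u}$ is then a union of cosets in $\sg_{x,-t}$.

For a polar part $(y,\bs)$, let $\cA(y,\bs)$ be the set of $x\in\cA$ such that $\alpha(x)=\alpha(y)$ for every root $\alpha$ occurring in some $s_i$.
For such $x$, the same elements of $\sg$ define a polar part $(x,\bs)$, whose cosets meet those of $(y,\bs)$.
By Lemma \ref{lemm:lift} (i), one standard datum then has both polar parts.
\begin{lemm}\label{lemm:face}
Let $\xi=(y,\bs,u,Y)$ be a state of type (I).
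Let $(x,t)\preceq(y,u)$, with $t>0$ and $x\in\cA(y,\bs)$.
Let $\Omega$ be the set of $G_y^+$-conjugates of the quadruples $(x,\bs,t,X)$, where $X\in\sg_{x,-t}$ commutes with $\bs$ and is contained in the coset $Y$.
Assume that these are states.
Then $S(\xi)$ acts on $\Omega$, and
\[
Q(\xi)\cong\bigoplus_{\eta\in S(\xi)\backslash\Omega}Q(\eta)^{\oplus[S(\eta):S(\eta)\cap S(\xi)]}.
\]
The states and the multiplicities on the right-hand side do not depend on $F$.
\end{lemm}
\begin{proof}
Choose a standard datum $\Psi$ with polar parts $(x,\bs)$ and $(y,\bs)$.
We have $e^H_{y,u,Y}=\sum_Xe^H_{x,t,X}$, with $X$ as in the statement.
The stabilizer of $(x,\bs)$ in $G_y^+$ is $H_y^+G_x^+$.
So (\ref{eqn:move}) gives an orthogonal decomposition
\[
e(\xi)=\sum_{\eta\in\Omega}e(\eta).
\]
The group $S(\xi)/G_x^+\subset\sG_x$ is generated by $G_y^+/G_x^+$ and the stabilizer of $(\bs,Y)$ in $\sG_y$.
Hence it preserves $\Omega$.
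The orbit of $\eta$ contributes to $Q(\xi)$ the module $\cH e(\eta)$ with multiplicity
\[
\mu(\xi)\,[S(\xi):S(\eta)\cap S(\xi)]=\mu(\eta)\,[S(\eta):S(\eta)\cap S(\xi)].
\]
The set $\Omega$ and all these indices are defined in terms of $\sG_x$ acting on $\sg$, which gives the last assertion.
\end{proof}
\begin{lemm}\label{lemm:lower}
Let $\eta$ be a state of type (II) and level $t$.
There is a state $\xi$ of type (I) and level $<t$, chosen independently of $F$, such that $Q(\eta)\cong Q(\xi)$.
\end{lemm}
\begin{proof}
Write $\eta=(x,\bs,t,X)$, and take $\lambda$ and $\mathsf{m}$ as in Lemma \ref{lemm:cochar}.
After conjugating by $\sG_x(k)$, we may assume $\lambda\in X_*(\bT)$.
For small $\varepsilon>0$, put $(y,u)=(x+\varepsilon\lambda,t-2\varepsilon)$.
Then $\xi=(y,\bs,u,X)$ is a state of type (I), with $(x,t)\preceq(y,u)$ and $x\in\cA(y,\bs)$.

The cosets at $(x,t)$ which occur in Lemma \ref{lemm:face} are the elements of
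\[
X+\bigoplus_{j\geq3}\bigl(\mathsf{m}(j)\cap\sg_{x,-t}\bigr).
\]
They are nilpotent, so that lemma applies.
The group $H_y^+/H_x^+$ is filtered by the weights of $\lambda$, with graded pieces $\mathsf{m}(j)\cap\sg_{x,0}$ for $j\geq1$.
By Lemma \ref{lemm:cochar} (ii), $\mathrm{ad}(X)$ maps the $j$-th piece onto $\mathsf{m}(j+2)\cap\sg_{x,-t}$.
Hence these cosets form one $H_y^+$-orbit, and $\Omega$ is the $G_y^+$-orbit of $\eta$.

By Lemma \ref{lemm:cochar} (iii), we have $S(\eta)\subset G_{y,0}$.
Since $\bs$ and $X$ are homogeneous for $\lambda$, the image of $S(\eta)$ in $\sG_y$ also fixes them.
Thus $S(\eta)\subset S(\xi)$, and the multiplicity in Lemma \ref{lemm:face} is $1$.
\end{proof}
It remains to treat the cells which reach level $0$.
\begin{lemm}\label{lemm:end}
Let $\xi=(y,\bs,u,Y)$ be a state of type (I).
Suppose that $(z,0)\preceq(y,u)$ for some $z\in\cA(y,\bs)$.
Then the isomorphism class of the image of $Q(\xi)$ in $\Cart(\cP)$ does not depend on $F$.
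\end{lemm}
\begin{proof}
By Lemma \ref{lemm:face}, moving $(y,u)$ towards $(z,0)$ inside its cell does not change $Q(\xi)$.
So we may assume $G_{y,r_1/2}\subset G_z^+$.
Choose a standard datum $\Psi$ with polar parts $(y,\bs)$ and $(z,\bs)$.
It is conjugate to some $\Psi_b$, and we transport (\ref{eqn:DF}) and (\ref{eqn:value}) to it.

For an irreducible representation $\rho$ of $H_y^+/H_z^+$, put
\[
\tau(\rho)=\ind_{H_y^+G_z^+}^{G_y^+}(\wt\zeta_z\otimes\rho).
\]
By (\ref{eqn:move}) for $e=e_{H_z^+}$, the stabilizer of $\zeta_z$ in $G_y^+$ is $H_y^+G_z^+$.
So $\tau(\rho)$ is irreducible by Clifford theory.
We claim that $\tau(\rho)=\sY_{\Psi,y}(\rho)$.

The groups $J^i_y$ lie in $G_z^+$, so $K_y^+G_z^+=H_y^+G_z^+$.
The characters $\theta_y$ and $\theta_z$ agree on $K_y^+\cap K_z^+$.
By (\ref{eqn:unique}) and Mackey's formula, $\zeta_z$ contains $\theta_y|_{K_y^+\cap G_z^+}$.
Hence $\wt\zeta_z\otimes\rho_0$ contains $\theta_y$ for some irreducible $\rho_0$, and then $\tau(\rho_0)=\zeta_y$ by (\ref{eqn:unique}).
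Using (\ref{eqn:DF}) at $z$ and at $y$, we get
\[
\cI(\ind_{H_y^+}^H\rho_0)\cong\ind_{G_y^+}^G\zeta_y\cong\cI(\ind_{H_y^+}^H1).
\]
Thus $\ind_{H_y^+}^H\rho_0$ has a non-zero map to the trivial representation, so $\rho_0$ is trivial.
Consequently $\wt\zeta_z\otimes\rho$ contains $\theta_y\rho$ for every $\rho$, and the claim follows from (\ref{eqn:unique}).

The representations in $e^H_{y,u,Y}$ are trivial on $H_z^+$.
By the claim and (\ref{eqn:DF}),
\[
\cH e(\xi)\cong\cI\bigl(\cH(H)e^H_{y,u,Y}\bigr)^{\oplus\dim\zeta_y}.
\]
Let $\mathsf{U}\subset\sG_z$ be the stabilizer of $\bs$ in $G_{y,u}/G_z^+$, which is $H_{y,u}/H_z^+$.
Let $\chi$ be its character given by $Y$.
By (\ref{eqn:value}), the image of $\cI(\cH(H)e^H_{y,u,Y})$ in $\Cart(\cP)$ corepresents the functor
\[
\mathbb{V}\longmapsto\mathbb{V}(z,\bs)^{(\mathsf{U},\chi)}.
\]
This functor does not depend on $F$.
Neither does $\mu(\xi)$, nor $\dim\zeta_y$ by (\ref{eqn:dimzeta}).
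\end{proof}
\begin{prop}\label{prop:Q}
For every state $\xi$, the isomorphism class of the image of $Q(\xi)$ in $\Cart(\cP)$ does not depend on $F$.
\end{prop}
\begin{proof}
By Lemmas \ref{lemm:jordan} and \ref{lemm:lower}, we may replace $\xi$ by a state $(y,\bs,u,Y)$ of type (I) and strictly smaller level.
Choose $(z,t)\preceq(y,u)$ with $z\in\cA(y,\bs)$ and $t$ minimal.
If $t=0$, we conclude by Lemma \ref{lemm:end}.
If $t>0$, then Lemma \ref{lemm:face} reduces us to finitely many states of type (I) and level $t\leq u$, and we repeat the process.

The minimum $t$ is taken over a polyhedron.
Its defining inequalities have linear parts in a finite set of integral forms depending only on $\Phi$, and constant terms in $\frac1n\ZZ$.
By Cramer's rule, $t\in\frac1{n'}\ZZ$ for an integer $n'$ depending only on $\Phi$.
Since the level decreases strictly, the process terminates.
All choices in it can be made independently of $F$.
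\end{proof}

\subsection{Comparison of two local fields}
Let $F'$ be another local field with residue field $k$.
Put $G'=\bG(F')$ and $\cH'=\cH(G')$.
Applying Theorem \ref{thm:model} to both fields, we obtain an equivalence
\[
\mathcal{F}\colon\Rep_\Lambda(G)\simeq\Cart(\cP)\simeq\Rep_\Lambda(G').
\]
By Proposition \ref{prop:Q}, we have $\mathcal{F}(Q(\xi))\cong Q'(\xi)$ for every state $\xi$.
\begin{thm}\label{thm:main}
There is an isomorphism of $\Lambda$-algebras $\cH\cong\cH'$ sending $e_{K_m}$ to $e_{K'_m}$ for every $m\geq1$.
\end{thm}
\begin{proof}
Put $f_0=e_{K_1}$, and $f_m=e_{K_{m+1}}-e_{K_m}$ for $m\geq1$.
Let $o\in\cA$ be the origin.
By (\ref{eqn:DF}) and (\ref{eqn:value}) for the trivial datum, the image of $\cH f_0$ corepresents $\mathbb{V}\mapsto\mathbb{V}(o,0)$.
For $m\geq1$, the idempotent $f_m$ is the sum of the $e(o,0,m,X)$ over the non-zero $X\in\sg$.
The number $\mu(o,0,m,X)$ is the size of the $\bG(k)$-orbit of $X$.
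Hence
\[
\cH f_m\cong\bigoplus_{X\in\bG(k)\backslash(\sg\setminus\{0\})}Q(o,0,m,X).
\]
We can therefore choose isomorphisms $\mathcal{F}(\cH f_m)\cong\cH'f'_m$ for all $m\geq0$.
Now
\[
\cH=\bigoplus_{a,b\geq0}f_a\cH f_b=\bigoplus_{a,b\geq0}\Hom_G(\cH f_a,\cH f_b),
\]
and the multiplication is the opposite of the composition.
The same holds for $\cH'$.
So $\mathcal{F}$ induces an isomorphism $\cH\cong\cH'$ sending $f_m$ to $f'_m$.
\end{proof}
\begin{cor}\label{cor:mult}
Let $C$ be a field with a homomorphism $\Lambda\to C$, for example an algebraically closed field of characteristic different from $p$.
Then $\mathcal{F}$ induces an equivalence $\Rep_C(G)\simeq\Rep_C(G')$.
For every smooth $C$-representation $\pi$, and all $x\in\cA$, $t>0$ and $X\in\sg_{x,-t}$, we have
\[
\dim_Ce^G_{x,t,X}\,\pi=\dim_Ce^{G'}_{x,t,X}\,\mathcal{F}(\pi).
\]
\end{cor}
\begin{proof}
A smooth $C$-representation is a $C$-module object of the $\Lambda$-linear category $\Rep_\Lambda(G)$.
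This gives the equivalence.
For $\xi=(x,0,t,X)$, we have $\Hom_G(Q(\xi),\pi)=(e^G_{x,t,X}\pi)^{\oplus\mu(\xi)}$, and similarly for $G'$.
\end{proof}
\begin{rmk}\label{rmk:sharp}
Take $F=\QQ_p$ and $F'=\mathbb{F}_p((t))$.
\begin{enumerate}
\item Theorem \ref{thm:main} fails for $\bG=\mathrm{PGL}_p$.
The non-zero $\Lambda$-algebra homomorphisms $\cH\to\mathbb{C}$ are the smooth characters of $F^\times/F^{\times p}$.
There are finitely many for $F$, and infinitely many for $F'$.
\item The equivalences of \cite{Ban} exist with $\QQ_\ell$-coefficients, but Theorem \ref{thm:main} fails over $\QQ_\ell$, even for $\bG=\mathbb{G}_m$.
The group $K_1/K_m$ has exponent $p^{m-1}$, while $K'_1/K'_m$ has exponent less than $pm$.
So for large $m$, the two Hecke algebras of level $m$ involve different cyclotomic extensions of $\QQ_\ell$.
\end{enumerate}
\end{rmk}

\end{document}
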